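# Global well-posedness for 2D fully nonlinear wave equations without weights, and the sharp null condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cai, Lei and Masmoudi proved small-data global existence for quadratic fully nonlinear wave equations on $\mathbb R^{1+2}$ under the null condition, for data in weighted Sobolev spaces. We remove the weights. For $\Box u=F(\partial^2u)$ and $N\ge20$, all sufficiently small data in the unweighted space $H^N$ give global solutions if and only if the quadratic, cubic and quartic parts of $F$ satisfy the null condition. In that case the top-order energy is uniformly bounded and the solution scatters.

## 1. Introduction

Consider
$$\Box u=F(\partial^2u),\qquad (u,\partial_tu)|_{t=0}=(f_0,f_1),\qquad (t,x)\in\mathbb R^{1+2},\tag{1.1}$$
where $\Box=\partial_t^2-\Delta$ and $\partial=(\partial_t,\nabla)$. The function $F$ is smooth near $0$ on the symmetric $3\times3$ matrices, with $F(0)=0$ and $F'(0)=0$. Near $\partial^2u=0$ the equation can be solved for $\partial_t^2u$, and we always use this branch.

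Let $m=\operatorname{diag}(1,-1,-1)$ act on covectors, and let $F_k$ be the Taylor term of $F$ of degree $k$. The *null condition of order $k$* is
$$F_k(\ell\otimes\ell)=0\quad\text{whenever }m(\ell,\ell)=0.\tag{N$_k$}$$

### Previous results

Alinhac [1] proved global existence for 2D quasilinear equations with the quadratic and cubic null conditions and small compactly supported data. Cai, Lei and Masmoudi [2] treated (1.1) for quadratic $F$ satisfying (N$_2$), without compact support. Their norms involve at least seven applications of $\nabla$, $r\partial_r$ and $\partial_\theta$, and their bound for the top energy grows like $t^\gamma$. Hou and Yin [8] removed compact support for general 2D quasilinear null-form equations, again in weighted spaces. For localized data, Dong, LeFloch and Lei [3] and Li [12] proved that the top energy is bounded; for scattering see [13].

Recent work lowers the decay required of the data in three dimensions:

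- Gao and Yin [5] need the weight $\langle x\rangle^{1+\mu}$ for the irrotational Chaplygin gas.
- For cubic equations, Gao, Li and Yin [4] obtain global existence with the weight $\langle x\rangle^\mu$, and almost global existence without weights.
- Zhang and Zhou [15] treat quadratic null forms assuming angular regularity.

In two dimensions, the survey in [5, Table 1] lists global existence without weights or angular regularity only for quintic nonlinearities. Unweighted results are known for the semilinear wave map equation [14] and for cubic quasilinear Schrödinger flows [9]. I know of none for the equation of [2].

### New results

**Theorem 1.** *Assume* (N$_2$), (N$_3$), (N$_4$), *and let $N\ge20$ be an integer. There are $\varepsilon_0,C>0$, depending only on $F$ and $N$, such that if*
$$\varepsilon:=\|(\nabla f_0,f_1)\|_{H^N(\mathbb R^2)}\le\varepsilon_0,$$
*then (1.1) has a unique global solution with $\partial u\in C(\mathbb R;H^N)$. Moreover:*

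1. $\|\partial u\|_{L^\infty_tH^N}+\|\partial u\|_{L^4_tW^{N-7,\infty}}\le C\varepsilon$.
2. *There are free waves $u_\pm$ with $\partial u_\pm(0)\in H^N$ and $\|\partial(u-u_\pm)(t)\|_{\dot H^s}\to0$ as $t\to\pm\infty$, for $0<s<N$.*
3. *If $(\nabla f_0,f_1)\in H^{N+1}$, with norm of any size, then $\|\partial u\|_{L^\infty_tH^{N+1}}\le C\|(\nabla f_0,f_1)\|_{H^{N+1}}$.*

**Theorem 2.** *If one of* (N$_2$), (N$_3$), (N$_4$) *fails, then for every $N$ there are data in $C_c^\infty$, with arbitrarily small $\|(\nabla f_0,f_1)\|_{H^N}$, for which (1.1) has no global smooth solution.*

For quadratic $F$, conditions (N$_3$) and (N$_4$) are empty. Theorem 1 therefore covers every equation in the main theorem of [2], with no weight, no angular regularity and no energy growth. It uses more ordinary derivatives than [2], and I have not optimized the number 20.

The quartic condition is specific to unweighted data. For example, $\Box u=(\partial_t^2u)^4$ has global solutions for small multiples of any fixed $C_c^\infty$ data [7], yet Theorem 2 applies to it.

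### Method

Unweighted data have no uniform decay rate. In its place we control the solution along all causal curves, in a norm dual to the 2-variation. We then define a ghost weight as a supremum of line integrals over causal curves, which gives energy estimates with no loss of derivatives. The bounds along curves are recovered from the Radon transform and an exact trilinear identity.

The ghost weight is Alinhac's idea [1]. Pairing plane-wave decompositions with the energy flux through null planes is Tataru's [14]. The use of 2-variation follows [6, 11]. Reduction to the null form $Q_0$ followed by a quadratic normal form is a known device; see for instance [12].

We quote three standard results.

- **(L)** The local theory for (1.1) [7, Ch. VI]: existence and uniqueness, stability of $\partial u$ in $L^2$, persistence of regularity, finite propagation speed, and continuation while $\|\partial u\|_{H^N}$ stays small.
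- **(S)** If $\hat f$ is supported in $|\xi|\sim\lambda$ in $\mathbb R^2$, then $\|e^{\pm it|D|}f\|_{L^4_tL^\infty_x}\lesssim\lambda^{3/4}\|f\|_{L^2}$ [10].
- **(V)** Put $\operatorname{Var}(y)=\sup_{t_0<t_1<\cdots}(\sum\|y(t_i)-y(t_{i-1})\|^2)^{1/2}$ and $\|y\|_{V^2}=\sup\|y\|+\operatorname{Var}(y)$. A continuous Hilbert-valued $y$ can be written as $\sum c_jy_j$ with $\sum|c_j|\lesssim\|y\|_{V^2}$, where each $y_j$ is a step function whose successive values have $\ell^4$ norm at most 1. This is the embedding $V^2\subset U^4$ [6, 11].

## 2. Structure of the equation

Assume (N$_2$)–(N$_4$) until Section 7. Write $u_\alpha=\partial_\alpha u$, $Q_0(a,b)=m(da,db)$ and $q_{\alpha\beta}=Q_0(u_\alpha,u_\beta)$.

**Lemma 2.1.** *For small $\partial^2u$, equation (1.1) is equivalent to*
$$\Box u=B^{\alpha\beta}(\partial^2u)\,q_{\alpha\beta}+R(\partial^2u),\tag{2.1}$$
*where $B,R$ are smooth, $B$ is symmetric, and $R(p)=O(|p|^5)$.*

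*Proof.* Up to sign, null covectors are $\ell=(y^2+z^2,y^2-z^2,2yz)$. The entries of $\ell\otimes\ell$ span the binary quartics. So the $m$-traceless symmetric matrices have linear coordinates $x_0,\dots,x_4$ in which $\ell\otimes\ell=(y^4,y^3z,\dots,z^4)$.

The homogeneous polynomials vanishing on this set are generated by the quadrics $x_ix_j-x_kx_l$ with $i+j=k+l$. Indeed, modulo these quadrics a monomial is determined by its degree and its index sum. The quadrics span a space of dimension $15-9=6$.

The six quadrics $q_{\alpha\beta}(p)=m^{\mu\nu}p_{\alpha\mu}p_{\beta\nu}$ vanish on the same set, and they are independent on traceless matrices. To see this, suppose $b^{\alpha\beta}q_{\alpha\beta}=0$ with $b$ symmetric, and take $p=\ell\otimes\ell+\ell'\otimes\ell'$. This gives $b(\ell,\ell')=0$ for all nonparallel null $\ell,\ell'$, so $b=0$.

Hence $F=c(p)\operatorname{tr}_mp+\tilde B^{\alpha\beta}(p)q_{\alpha\beta}+O(|p|^5)$ with $c(0)=0$. Divide the equation by $1-c$. ∎

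In Sections 2–6, $u$ is a smooth solution on $S=[0,T]\times\mathbb R^2$ with compact support in $x$. Constants are independent of $T$ and of the support.

Put $n=N-9$ and let $N'\in\{N,N+1\}$, so that $n\ge11$ and $\lfloor N'/2\rfloor+1\le n$. We take $N'=N$ except when proving Theorem 1(3). We use the following conventions.

- The *order* of $\partial^au$ is $|a|$. We set $\mathcal U=\{\partial^au:1\le|a|\le N'\}$ and $|\partial\mathcal U|=\sum_{U\in\mathcal U}|\partial U|$.
- The letters $U,V$ denote members of $\mathcal U$. The letter $w$ denotes a *low* member, meaning one of order at most $n$.
- A *coefficient* $G$ is a smooth function of the derivatives of $u$ of orders $1,\dots,n+1$. Sums without indices are finite.
- $\rho(t)=\sum_{1\le|a|\le n+3}\|\partial^au(t)\|_{L^\infty}$, which is assumed small.

Let $g^{\alpha\beta}(\partial^2u)$ be the coefficients of the linearization of (2.1). Put $Q(a,b)=g(da,db)$ and $L=\partial_\alpha g^{\alpha\beta}\partial_\beta$. With $\mathsf B\xi=B^{\alpha\beta}\xi_\beta\,du_\alpha$, we have
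$$g(\xi,\eta)=m(\xi,\eta)-m(\mathsf B\xi,\eta)-m(\xi,\mathsf B\eta)-q_{\alpha\beta}(B^{\alpha\beta})'[\xi,\eta]-R'[\xi,\eta].\tag{2.2}$$
Here a prime denotes the derivative in $p$, evaluated on the symmetrized product of $\xi$ and $\eta$.

**Lemma 2.2.** *With $V'$ ranging over members of $\mathcal U$ of order at most that of $V$,*
$$m(dw,\xi)=\sum G\,g(dw',\xi)+\sum G\,Q(w',w'')\xi_\alpha+O(\rho^4|\xi|),\tag{2.3}$$
$$\begin{aligned}(\partial_\kappa g)(\xi,\eta)={}&\sum G\,g(dw,\xi)\eta_\alpha+\sum G\,g(dw,\eta)\xi_\alpha\\&+\sum G\,Q(w,w')\xi_\alpha\eta_\beta+O(\rho^4|\xi||\eta|),\end{aligned}\tag{2.4}$$
$$LV=\sum G\,Q(w,V')+\sum G\,Q(w,w')\partial_\alpha V'+O\Big(\rho^4\sum|\partial V'|\Big).\tag{2.5}$$

*Proof.* Taking $(\xi,\eta)=(du_\mu,du_\nu)$ in (2.2) gives a linear system for the $q_{\mu\nu}$ with matrix $I+O(\rho)$. Thus $q_{\mu\nu}=\sum G\,Q(u_\alpha,u_\beta)+O(\rho^6)$. Taking $\eta=du_\mu$ with $\xi$ arbitrary gives a similar system for the $m(du_\mu,\xi)$, and proves (2.3) for $w=u_\mu$. Taking $\eta=dw$ then proves (2.3) in general.

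By (2.3), it suffices to prove (2.4) and (2.5) with $m,Q_0$ in place of $g,Q$ on the right. For (2.4), differentiate (2.2).

For (2.5), let $V=\partial^au$ and apply $\partial^a$ to (2.1). The terms in which one factor $\partial^2u$ receives all the derivatives combine with $\Box V$ to give $g^{\mu\nu}\partial_\mu\partial_\nu V$. In any other term, the factor receiving the most derivatives has the form $\partial V'$, and each remaining factor receives at most $N'/2$ derivatives. According to whether $\partial V'$ lies inside $Q_0$, comes from $B$, or comes from $R$, we obtain the three kinds of terms in (2.5).

It remains to treat $(\partial_\mu g^{\mu\nu})\partial_\nu V$. The two $\mathsf B$ terms of (2.2) contribute
$$-\big(Q_0(B^{\alpha\nu},u_\alpha)+B^{\alpha\nu}\Box u_\alpha\big)\partial_\nu V-(\partial_\mu B^{\alpha\mu})Q_0(u_\alpha,V)-B^{\alpha\mu}Q_0(\partial_\mu u_\alpha,V).$$
This has the required form by the chain rule and (2.1). So do the contributions of the last two terms of (2.2). ∎

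## 3. Causal curves and the ghost weight

Let $K(t,x)$ be the set of $v\in\mathbb R^2$ such that $(1,v)$ is causal for the Lorentzian metric with inverse $g$. It is a filled ellipse close to the unit disk. A one-form is *positive* if it is nonnegative on all these vectors. The forms and weights to which we apply the norms below are smooth on $S$ with bounded derivatives.

A *curve* $\gamma=(x,v)$ on a compact interval $I\subset[0,T]$ consists of a Lipschitz path $x(t)$ and a measurable $v(t)\in K(t,x(t))$. Its *defect* is $\operatorname{def}\gamma=\int_I|x'-v|\,dt$, and it is *admissible* if its defect is at most 1. For a one-form $A$ and a function $\psi$, put
$$A[\gamma](t)=A_{(t,x(t))}(1,v(t)),\qquad(\psi\circ\gamma)(t)=\psi(t,x(t)).$$
Then
$$(\psi\circ\gamma)'=d\psi[\gamma]+\nabla\psi\cdot(x'-v).\tag{3.1}$$

For a function $a$ on $I$, define $\|a\|_*=\sup\{|\int_Iya\,dt|:\|y\|_{V^2}\le1\}$. We have
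$$\|a\|_*\le\|a\|_{L^1},\qquad\|ya\|_*\le\|y\|_{V^2}\|a\|_*,\qquad\operatorname{Var}(f)\le3\|f'\|_*.\tag{3.2}$$
The second inequality holds because $V^2$ is an algebra. For the third, test with $y=\sum c_i1_{[t_{i-1},t_i)}$, where $\sum c_i^2=1$.

Define the energy form of $A$ by
$$\widehat A=g(A,dt)A-\tfrac12g(A,A)\,dt.$$
It is positive by the dominant energy property. Hence $A\mapsto\widehat A(1,v)^{1/2}$ is a seminorm for each $v\in K$. With suprema over admissible curves, set
$$[A]=\|A\|_{L^\infty}+\sup_\gamma\Big(\int\widehat A[\gamma]\,dt\Big)^{1/2},\qquad\|A\|=[A]+\sup_\gamma\|A[\gamma]\|_*,$$
$$\|\psi\|_{\mathcal W}=\|\psi\|_{L^\infty}+\|d\psi\|.$$

If $\xi$ is positive, then $g(\xi,\xi)\ge0$, so $\widehat\xi[\gamma]\lesssim|\xi|\,\xi[\gamma]$. This gives
$$\|\xi\|\lesssim\|\xi\|_{L^\infty}+\sup_\gamma\int\xi[\gamma]\,dt\quad(\xi\text{ positive}),\qquad\|\widehat A\|\lesssim[A]^2.\tag{3.3}$$
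By (3.1) and (3.2), $\|\psi\circ\gamma\|_{V^2}\lesssim\|\psi\|_{\mathcal W}$. Therefore
$$\|\psi A\|\lesssim\|\psi\|_{\mathcal W}\|A\|,\qquad\|\psi_1\psi_2\|_{\mathcal W}\lesssim\|\psi_1\|_{\mathcal W}\|\psi_2\|_{\mathcal W}.\tag{3.4}$$

The bootstrap quantity is
$$\delta=\delta(T)=\|\rho\|_{L^4\cap L^\infty[0,T]}+[du]+\sum_{1\le|a|\le n+1}\|d\partial^au\|.$$
**We assume that $\delta$ and $\varepsilon$ are below a small constant, and we shall prove $\delta\lesssim\varepsilon$.** Lipschitz functions preserve $V^2$, so the chain rule and (3.2) give $\|G\|_{\mathcal W}\lesssim1$ for every coefficient $G$.

**Lemma 3.1 (ghost weight).** *For every one-form $A$ there is a function $\phi$ such that $d\phi-A$ is positive and $\|\phi\|_{\mathcal W}\lesssim\|A\|$.*

*Proof.* Normalize $\|A\|=1$ and define
$$\phi_0(t,y)=\sup\Big\{\int_0^tA[\gamma]\,ds-\operatorname{def}\gamma:\ \gamma\text{ any curve on }[0,t]\text{ with }x(t)=y\Big\}.$$
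A curve splits into at most $1+\operatorname{def}\gamma$ admissible pieces, so $\phi_0\le1$. The constant curve gives $\phi_0\ge-1$.

To move the endpoint from $y$ to $y'$, add a linear displacement on $[t-h,t]$ and set $v=0$ there. This lowers the functional by at most $|y-y'|+Ch$. Letting $h\to0$ shows that $\phi_0$ is 1-Lipschitz in space.

Extending a curve by a constant path gives $\phi_0(t+h,y)\ge\phi_0(t,y)-Ch$. Conversely, a curve ending at $(t+h,y)$ has value at most
$$\phi_0(t,x(t))-|x(t)-y|+Ch\le\phi_0(t,y)+Ch.$$
So $\phi_0$ is Lipschitz on $S$ with an absolute constant.

Extend curves by short segments with velocity in the interior of $K(t,y)$. This shows that $d\phi_0-A$ is positive wherever $\phi_0$ is differentiable.

Now contract the time interval slightly and mollify at a small scale, obtaining a smooth $\phi_1$ on $S$. Since $A$ and $g$ are uniformly continuous, we can arrange that $(d\phi_1-A)(1,v)\ge-1/(1+T)$ for all $v\in K$. Put $\phi=\phi_1+t/(1+T)$. Then $\xi=d\phi-A$ is positive and $|\phi|+|d\phi|\lesssim1$. By (3.1), $\int\xi[\gamma]\lesssim1$ on admissible curves. Hence $\|\xi\|\lesssim1$ by (3.3), which proves the lemma. ∎

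For $\omega\in\mathbb S^1$, put $\sigma=t-\omega\cdot x$ and $\ell=d\sigma$. The next lemma says that $\sigma$ is almost monotone along admissible curves.

**Lemma 3.2.** *There is a positive $g$-null form $\tilde\ell$ such that, uniformly in $\omega$,*
$$\tilde\ell=(I-\mathsf B)^{-1}\ell+O(\rho^2),\qquad\|\tilde\ell-\ell\|\lesssim\delta.$$
*Along every admissible curve,*
$$\sigma\circ\gamma=s+r,\qquad s'=\tilde\ell[\gamma]\ge0,\qquad\|r'\|_*+\|r\|_{V^2}\lesssim1.\tag{3.5}$$

*Proof.* Let $\eta=(I-\mathsf B)^{-1}\ell$. Then $\eta-\ell=\sum G\,du_\alpha$ has norm $O(\delta)$. Since $m(\eta-\mathsf B\eta,\eta-\mathsf B\eta)=0$, formulas (2.2) and (2.3) give
$$g(\eta,\eta)=\sum G\,Q(w,w')+O(\rho^4).$$
Put $\tilde\ell=\eta+\kappa\,dt$, where $\kappa$ is the small root of $g(\tilde\ell,\tilde\ell)=0$. This form is null and close to $\ell$, hence positive. The quadratic formula gives $\kappa=G\,g(\eta,\eta)$.

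The identity $Q(w,w)\,dt=2g(dw,dt)\,dw-2\widehat{dw}$, polarization, (3.3) and (3.4) show that $\|Q(w,w')\,dt\|\lesssim\delta^2$. A form of size $O(\rho^4)$ has norm $O(\delta^4)$. This proves the bounds on $\tilde\ell$.

Finally, choose $r=0$ at the initial point of $\gamma$. Then (3.5) follows from (3.1) and (3.2). ∎

## 4. The energy estimate

For a constant vector $Y$, define the current
$$J_Y^\alpha[a,b]=\tfrac12\big(g^{\alpha\beta}\partial_\beta a\,Yb+g^{\alpha\beta}\partial_\beta b\,Ya-Y^\alpha Q(a,b)\big).$$
If $Y$ is future timelike, then $J_Y[a,a]$ is future causal or zero. Put $\langle\xi,\eta\rangle=|\xi\wedge\eta|+|g(\xi,\eta)|$. For constant vectors $X,Y$ we have
$$Q(a,b)\,Yc=da\cdot J_Y[b,c]+db\cdot J_Y[a,c],\tag{4.1}$$
$$(Xa)\,A\cdot J_Y[b,c]=(Xb)\,A\cdot J_Y[a,c]+O\big(\langle da,db\rangle\langle A,dc\rangle\big),\tag{4.2}$$
$$\langle A,dc\rangle^2\lesssim\widehat A\cdot J_{\partial_t}[c,c].\tag{4.3}$$

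Identity (4.1) follows by expansion. For (4.2), let $\eta=Xa\,db-Xb\,da$, so that $|\eta|\lesssim|da\wedge db|$. Twice the difference of the main terms is
$$g\big(\eta,(Yc)A-A(Y)dc\big)+g(A,dc)\,\eta(Y),$$
which has the stated size.

For (4.3), let $\mathbf n=g^{\alpha0}\partial_\alpha$. In an orthonormal frame with time direction $\mathbf n$, expansion gives
$$4\widehat A\cdot J_{\mathbf n}[c,c]=g^{00}\big(g(A,dc)^2+|A\wedge dc|^2\big).$$
Since $\partial_t-\mathbf n/2$ is future timelike, (4.3) follows.

Define
$$E(t)=\sum_{U\in\mathcal U}\|\partial U(t)\|_{L^2}^2,\qquad E=\sup_{t\le T}E(t),\qquad M=\sup\Big|\int_0^\tau\!\!\int A\cdot J_Y[U,V]\,dx\,dt\Big|.$$
The last supremum is over $\tau\le T$, $\|A\|\le1$, $U,V\in\mathcal U$ and coordinate vectors $Y$. It is finite, since $M\lesssim TE$. By (4.3) and (3.3),
$$\|\langle A,dV\rangle\|_{L^2(S)}\lesssim[A]\,M^{1/2}.\tag{4.4}$$

**Proposition 4.1.** $E+M\lesssim E(0)$.

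*Proof.* We have $2\operatorname{div}J_Y[U,V]=LU\,YV+LV\,YU-(Yg)(dU,dV)$. By Lemma 2.2, this is a sum of terms
$$G\,Q(w,U')\partial V',\quad G\,Q(w,V')\partial U',\quad G\,Q(w,w')\partial U'\partial V',\quad O(\rho^4|\partial U'||\partial V'|),\tag{4.5}$$
where $U',V'$ have orders at most those of $U,V$ respectively.

Call a density $D$ *good* if, for all $\psi$ and all $\tau\le T$,
$$\Big|\int_0^\tau\!\!\int\psi D\Big|\lesssim\delta\,\|\psi\|_{\mathcal W}(M+E).$$
A good density multiplied by a coefficient is good. Densities of size $O(\rho^4|\partial\mathcal U|^2)$ are good.

*Step 1: $Q(w,w')\,XU\,YV$ is good.* By (4.1) and (4.2), it equals
$$(Xw'\,dw+Xw\,dw')\cdot J_Y[U,V]+O\big(\langle dw',dU\rangle\langle dw,dV\rangle+\langle dw,dU\rangle\langle dw',dV\rangle\big).$$
Use (3.4) and the definition of $M$ for the first term, and (4.4) for the error.

*Step 2: $Q(w,U)\,YV$ is good.* We use induction on the sum of the orders of $U$ and $V$. By (4.1),
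$$Q(w,U)\,YV=dw\cdot J_Y[U,V]+dU\cdot J_Y[w,V].$$
The first term is good by the definition of $M$. If $U$ is low, so is the second, and this starts the induction.

Otherwise write $U=XU_1$, with $U_1\in\mathcal U$ of one order less. Integration by parts gives
$$\begin{aligned}\iint\psi\,dU\cdot J_Y[w,V]={}&O(\delta\|\psi\|_{L^\infty}E)-\iint XU_1\,d\psi\cdot J_Y[w,V]\\&-\iint\psi\,XU_1\operatorname{div}J_Y[w,V].\end{aligned}$$
By (4.2), the first integrand on the right equals
$$Xw\,d\psi\cdot J_Y[U_1,V]+O\big(\langle dw,dU_1\rangle\langle d\psi,dV\rangle\big).$$
Its integral is $O(\delta\|\psi\|_{\mathcal W}M)$ by (3.4) and (4.4).

In the last integral, use (4.5) with $w$ in place of $U$. Then $U'$ is low and $\partial U'$ is a coefficient. We obtain terms covered by Step 1, terms $O(\rho^4|\partial\mathcal U|^2)$, and terms $G\,Q(w',V')\,XU_1$. The latter are good by the induction hypothesis.

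*Step 3.* By Steps 1 and 2, $\operatorname{div}J_Y[U,V]$ is good. Taking $\psi=1$, $Y=\partial_t$ and $U=V$ gives
$$E\lesssim E(0)+\delta(M+E).$$

Each $J_Y[U,V]$ is a fixed linear combination of future causal currents $J=J_{Y'}[U\pm V,U\pm V]$, with $Y'\in\{\partial_t,\partial_t+\frac12\partial_1,\partial_t+\frac12\partial_2\}$. Given $\|A\|\le1$, take $\phi$ from Lemma 3.1. Then
$$\iint A\cdot J\le\iint d\phi\cdot J=\Big[\int\phi J^0dx\Big]_0^\tau-\iint\phi\operatorname{div}J\le CE+C\delta(M+E).$$
The same holds for $-A$. Hence $M\lesssim E+\delta(M+E)$, and the proposition follows because $\delta$ is small. ∎

By the equation and the Moser inequalities, $E(0)\lesssim\|(\nabla f_0,f_1)\|_{H^{N'}}^2$. From now on $N'=N$, so $E+M\lesssim\varepsilon^2$.

Put $\langle\xi,\eta\rangle_0=|\xi\wedge\eta|+|m(\xi,\eta)|$ and $S_j=S\cap\{j\le\sigma\le j+1\}$.

**Corollary 4.2.** *If $V\in\mathcal U$ and $z=\partial^au$ with $0\le|a|\le n+1$, then*
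$$\|\langle dz,dV\rangle_0\|_{L^2(S)}\lesssim\varepsilon,\qquad\sup_{\omega,j}\|\ell\wedge dV\|_{L^2(S_j)}\lesssim\varepsilon.\tag{4.6}$$

*Proof.* The first bound follows from (4.4) and $(g-m)(dz,dV)=O(\rho^2|\partial V|)$.

For the second, apply (4.4) to $A=\chi(\sigma-j)\ell$, where $\chi\in C_c^\infty$ equals 1 on $[0,1]$. By (3.5), $\int\chi(s+r-j)^2s'\,dt\lesssim1$. Since $\tilde\ell$ is null, this gives $[\chi(\sigma-j)\tilde\ell]\lesssim1$. Then $[A]\lesssim1$ by Lemma 3.2. ∎

Let $B_0=B(0)$, $Z=\frac12B_0^{\alpha\beta}u_\alpha u_\beta$ and $\tilde u=u-Z$. Then
$$\Box\tilde u=(B-B_0)^{\alpha\beta}q_{\alpha\beta}+R-B_0^{\alpha\beta}u_\alpha\partial_\beta\Box u.\tag{4.7}$$

This also gives the lowest-order energy bound. Multiply (4.7) by $\partial_t\tilde u$, integrate, move $\partial_\beta$ off $\Box u$, and use (2.1) and (2.3). The boundary terms are $O(\varepsilon\|\partial\tilde u\|_{L^\infty L^2})$. The bulk terms are either of the form $G\,Q(w,w')\,YV$, which is good by Step 2, or of size $O(\rho^4|\partial\mathcal U|(|\partial\mathcal U|+|\partial\tilde u|))$. Thus $\|\partial\tilde u\|_{L^\infty L^2}^2\lesssim\varepsilon^2+\varepsilon\|\partial\tilde u\|_{L^\infty L^2}$, and therefore
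$$\|\partial u\|_{L^\infty_tH^N}\lesssim\varepsilon.\tag{4.8}$$

## 5. The plane-wave profile

Let $\mathcal Rf(t,\sigma,\omega)$ be the integral of $f(t,\cdot)$ over the line $\omega\cdot x=t-\sigma$. For a constant vector $X$,
$$\mathcal R(Xf)=\big(\ell(X)\partial_\sigma+X^0\partial_t\big)\mathcal Rf.\tag{5.1}$$
In particular, $(t,\sigma)$-derivatives of $\mathcal Rf$ are transforms of derivatives of $f$. Define
$$P[z]=\frac1{4\pi}|D_\sigma|\,\mathcal R(\partial_tz-\omega\cdot\nabla z).$$
The two summands are respectively even and odd under reversal of the normal to the line. Radon inversion and (5.1) therefore give
$$dz(t,x)=\int_{\mathbb S^1}\ell\,P[z](t,t-\omega\cdot x,\omega)\,d\omega,\qquad\partial_tP[z]=\frac1{4\pi}|D_\sigma|\mathcal R\Box z.\tag{5.2}$$
The Fourier slice theorem gives
$$\||D_\sigma|\mathcal Rf\|_{L^2_{\sigma,\omega}}=c\|f\|_{\dot H^{1/2}},\qquad\|P[z]\|_{L^2_{\sigma,\omega}}=c'\|\partial z\|_{\dot H^{1/2}}.\tag{5.3}$$

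We use the space $\mathcal L=(L^2_t\cap L^\infty_t)L^2_{\sigma,\omega}$ and the norm
$$\|H\|_{\mathcal N}^2=\int_{\mathbb S^1}\sum_{j\in\mathbb Z}\Big(\int_j^{j+1}\!\!\int_0^T|H|\,dt\,d\sigma\Big)^2d\omega.$$
Note that $\|H\|_{\mathcal N}\le\|H\|_{L^1_tL^2_{\sigma,\omega}}$.

**Proposition 5.1.** *We can write $P[\tilde u]=P_1+P_2$ so that, for $|b|\le n+4$,*
$$\|\partial_{t,\sigma}^bP_1(0)\|_{L^2_{\sigma,\omega}}+\|\partial_t\partial_{t,\sigma}^bP_1\|_{\mathcal N}+\|\partial_{t,\sigma}^bP_2\|_{\mathcal L}\lesssim\varepsilon.$$

*Proof.* We first record two inequalities for covectors:
$$|a|\,|m(b,c)|\lesssim|b|\langle a,c\rangle_0+|c|\langle a,b\rangle_0,\tag{5.4}$$
$$|\ell\wedge a|\,\langle b,c\rangle_0\lesssim|\ell\wedge b|\langle a,c\rangle_0+|\ell\wedge c|\langle a,b\rangle_0.\tag{5.5}$$
Normalize all covectors to have length 1. Then $|a\wedge b|\approx\min_\pm|a\pm b|$, which gives (5.4).

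Also $|a\wedge b|=2^{-1/2}|a\otimes a-b\otimes b|$ is a Euclidean distance, so Ptolemy's inequality bounds $|\ell\wedge a||b\wedge c|$ as required in (5.5). The rest of (5.5) follows from
$$|m(b,c)|\lesssim|m(b,b)|+|b\wedge c|,\qquad|m(b,b)|\lesssim\min(|\ell\wedge b|,\langle a,b\rangle_0),$$
together with $|\ell\wedge a|\le|\ell\wedge c|+|a\wedge c|$.

Call $f$ *acceptable* if $|D_\sigma|\mathcal Rf=H_1+\partial_tH_2$, where $H_1$ and $H_2$, with up to $n+4$ derivatives in $(t,\sigma)$, are $O(\varepsilon)$ in $\mathcal N$ and $\mathcal L$ respectively. Linear combinations with coefficients that are bounded functions of $\omega$ remain acceptable.

It suffices to show that $\Box\tilde u$ is acceptable. We then take $P_2=H_2/4\pi$ and bound $P_1(0)$ by (5.3). There are three kinds of acceptable terms.

**(A) Terms of degree at least four.** These are
$$G(\partial^2u)\,V_1V_2\,Q_0(V_3,V_4),$$
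where the orders of the $V_i\in\mathcal U$ sum to at most 6. We also include $\partial^b[R(\partial^2u)]$, $|b|\le2$, multiplied by at most two derivatives of $u$, when the excess defined next is at most 2.

The *excess* of a product is the sum of $(\text{order}-2)_+$ over its factors, where $Q_0(V_3,V_4)$ counts as the two factors $\partial V_3,\partial V_4$. Initially it is at most 2. After at most $n+5$ differentiations it is at most $n+7<2(n+1)$. So at most one factor has order above $n+2$, and none has order above $N$.

If that factor is outside $Q_0$, apply (5.4). In all cases the differentiated term is bounded by a sum of terms $\rho^2\langle dz,dV\rangle_0$ as in (4.6), and $\rho^4|\partial\mathcal U|$. Both are $O(\varepsilon)$ in $L^1_tL^2_x$. By (5.3), the term is acceptable with $H_2=0$.

**(B) Tangential derivatives.** These are $X(V_1V_2V_3)$, where $X=X(\omega)$ is a bounded constant vector with $\ell(X)=0$, and the total order of the $V_i$ is 4 or 5. Up to $n+5$ derivatives of $V_1V_2V_3$ are $O(\rho^2|\partial\mathcal U|)$. By (5.1) and (5.3), the term is acceptable with $H_1=0$.

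**(C) Products of two null forms.** These are bilinear expressions in $\ell\wedge dz_1$ and in either $dz_2\wedge dz_3$ or $Q_0(z_2,z_3)$. Here the $z_i$ are derivatives of $u$ of total order at most 3, and at most one of them has order zero.

After at most $n+6$ differentiations we have terms $f$ of the same form, of total order at most $N$. If $z_1\in\mathcal U$, Cauchy–Schwarz and (4.6) give, uniformly in $\omega$,
$$\sum_j\|f\|_{L^1(S_j)}^2\lesssim\sup_j\|\ell\wedge dz_1\|_{L^2(S_j)}^2\,\|\langle dz_2,dz_3\rangle_0\|_{L^2(S)}^2\lesssim\varepsilon^4.$$
If $z_1=u$, apply (5.5) first. Hence $\|\mathcal Rf\|_{\mathcal N}\lesssim\varepsilon^2$.

The multiplier $|D_\sigma|(1-\partial_\sigma^2)^{-1}$ has its symbol in $H^1(\mathbb R)$. Its kernel is therefore integrable, and it is bounded on $\mathcal N$. So these terms are acceptable.

**Reduction to (A)–(C).** Insert (2.1) in (4.7) and expand $B$. Modulo terms (A), $\Box\tilde u$ is a linear combination of $(\partial_\mu u_\nu)q_{\alpha\beta}$ and $\partial_\nu(u_\mu q_{\alpha\beta})$. Each $q_{\alpha\beta}$ is a linear combination of expressions $Q_0(Yu,Yu)$, with $Y$ in a fixed finite set of future $m$-timelike vectors. We must therefore treat
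$$\partial_\mu z\;Q_0(Yu,Yu)\tag{5.6}$$
with $z=u_\nu$, and the first derivatives of (5.6) with $z=u$.

Put $\ell'=\ell/\ell(Y)$, which is bounded uniformly in $\omega$. Replacing $\partial_\mu z$ by $\ell'_\mu Yz$ produces an error of type (C). This leaves $Q_0(Yu,Yu)\,Yz$.

For covectors $\xi_1,\xi_2,\xi_3$, set
$$a=\xi_1(Y),\quad b=\xi_2(Y),\quad c=\xi_3(Y),\quad\tau=a+b+c,\quad\xi=\xi_1+\xi_2+\xi_3,$$
and let $v_i=\xi_i/\xi_i(Y)$ and $x_{ij}=m(v_i,v_j)$. Then
$$\begin{aligned}&4ab\,x_{12}+a(a-b)x_{11}+b(b-a)x_{22}+c(a+b)x_{33}\\&\quad=(a\tau-bc)\,m(v_2-v_3,v_1-\ell')+(b\tau-ac)\,m(v_1-v_3,v_2-\ell')\\&\qquad+m\big(\xi-\tau\ell',\ (a+b)(\ell'+v_3)+(a-b)(v_1-v_2)\big).\end{aligned}\tag{5.7}$$
To check this, substitute $\xi=av_1+bv_2+cv_3$ on the right and use $m(\ell',\ell')=0$. The coefficients of $m(v_i,\ell')$, $x_{13}$ and $x_{23}$ vanish. The coefficient of $x_{12}$ is $(a+b)^2-(a-b)^2$, and the diagonal terms are as displayed.

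Multiplying (5.7) by $abc$ makes it a polynomial identity. Read $\xi_1,\xi_2,\xi_3$ as differentiation of the three entries of $(u,u,z)$. The terms are as follows.

- The first term on the left is $4Q_0(Yu,Yu)\,Yz$.
- The other terms on the left contain $\Box u$ or a derivative of it, multiplied by two derivatives of $u$. By (2.1), they are of type (A).
- The first term on the right has symbol $(a^2+ab+ac-bc)\,m(c\xi_2-b\xi_3,\xi_1-a\ell')$. It gives terms (C) with $(z_1,z_2,z_3)$ equal to $(Y^2u,u,z)$, $(Yu,Yu,z)$, $(Yu,u,Yz)$ or $(u,Yu,Yz)$. When $z=u$, the first of these vanishes because $du\wedge du=0$. The second term on the right is symmetric to the first.
- The last term is of type (B), since $\xi_\mu-\tau\ell'_\mu$ is the symbol of $X=\partial_\mu-\ell'_\mu Y$ and $\ell(X)=0$.

When $z=u$, the order limits in (A)–(C) leave room for the one additional derivative. This completes the proof. ∎

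## 6. Closing the bootstrap

By (5.1) and Proposition 5.1, $P[\partial^a\tilde u]=P_1^a+P_2^a$, where $P_1^a,P_2^a$ obey the bounds of that proposition for $|b|\le n+4-|a|$.

### 6.1. The bound on $\rho$

Let $\mathcal H=L^2_\omega H^1_\sigma$. For $H\in\mathcal H$, the function $\int H(t-\omega\cdot x,\omega)\,d\omega$ is a free wave. Its part of frequency $\lambda$ has $L^2_x$ norm $O(\lambda^{-1/2}\|H_\lambda\|_{L^2})$, where $H_\lambda$ is the corresponding dyadic piece in $\sigma$. By (S), its $L^4L^\infty$ norm is at most
$$C\sum_\lambda\lambda^{1/4}\|H_\lambda\|_{L^2}\lesssim\|H\|_{\mathcal H}.$$
Its supremum is also $O(\|H\|_{\mathcal H})$. By (V), for time-dependent $H$,
$$\Big\|\int H(t,t-\omega\cdot x,\omega)\,d\omega\Big\|_{(L^4_t\cap L^\infty_t)L^\infty_x}\lesssim\|H\|_{V^2(\mathcal H)}.\tag{6.1}$$

The 2-variation of $H$ in $L^2_{\sigma,\omega}$ is at most
$$\Big\|\int_0^T|\partial_tH|\,dt\Big\|_{L^2_{\sigma,\omega}}\lesssim\|\partial_tH\|_{\mathcal N}+\|\partial_t\partial_\sigma H\|_{\mathcal N}.$$
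It is also at most $C\|H\|_{H^1_tL^2_{\sigma,\omega}}$. Apply the first bound to $P_1^a,\partial_\sigma P_1^a$ and the second to $P_2^a,\partial_\sigma P_2^a$. This gives
$$\|P[\partial^a\tilde u]\|_{V^2(\mathcal H)}\lesssim\varepsilon,\qquad|a|\le n+2.\tag{6.2}$$
By the energy bounds and Sobolev embedding, $|\partial^bZ|\lesssim\varepsilon\rho$ for $1\le|b|\le n+3$. So (5.2), (6.1) and (6.2) yield
$$\|\rho\|_{L^4\cap L^\infty}\lesssim\varepsilon.\tag{6.3}$$

### 6.2. Traces on curves

**Lemma 6.1.** *Let $f=\sum f_j$ on $I$, where the $f_j$ are Lipschitz and vanish outside closed subintervals $I_j$ of bounded overlap. Then $\|f'\|_*^2\lesssim\sum\|f_j'\|_*^2$.*

*Proof.* Let $\|y\|_{V^2}\le1$ and choose $t_j\in I_j$. Then
$$\int yf_j'=\int(y-y(t_j))1_{I_j}f_j'+y(t_j)\int f_j'.$$
The first term is $O(\operatorname{Var}(y|_{I_j})\|f_j'\|_*)$, and $\sum_j\operatorname{Var}(y|_{I_j})^2\lesssim1$. The second is at most $\|f_j'\|_*$ in absolute value. It vanishes unless $I_j$ contains an endpoint of $I$, which happens for boundedly many $j$. Sum and apply Cauchy–Schwarz. ∎

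For a smooth function $H(t,\sigma)$, put $\|H\|_{\mathcal Z}^2=\sum_jc_j^2$, where
$$c_j=\sum_{i\le2}\Big(\sup_{|\sigma-j|\le1}|\partial_\sigma^iH(0,\sigma)|+\int_0^T\sup_{|\sigma-j|\le1}|\partial_t\partial_\sigma^iH|\,dt\Big).$$
Proposition 5.1 and the embedding $W^{1,1}\subset L^\infty$ in $\sigma$ give
$$\int_{\mathbb S^1}\|P_1^a(\cdot,\cdot,\omega)\|_{\mathcal Z}\,d\omega\lesssim\varepsilon,\qquad|a|\le n+1.\tag{6.4}$$

**Lemma 6.2.** *Let $s,r$ be as in (3.5), and let $f(t)=H(t,s(t)+r(t))$. Then*
$$\|f'\|_*+\Big(\int f^2s'\,dt\Big)^{1/2}\lesssim\|H\|_{\mathcal Z}.$$

*Proof.* Use a smooth partition of unity to write $H=\sum H_j$, with $H_j$ supported in $|\sigma-j|\le1$. Since $r$ is bounded, $f_j=H_j(t,s+r)$ vanishes outside $I_j=\{t:|s(t)-j|\le C\}$. Since $s$ is monotone, these sets are intervals of bounded overlap, and $\int_{I_j}s'\lesssim1$. As $|f_j|\lesssim c_j$, the bound on $\int f^2s'$ follows.

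Next, $f_j'=\partial_tH_j+h_js'+h_jr'$, where $h_j=\partial_\sigma H_j(t,s+r)$. The first two terms are $O(c_j)$ in $L^1$. On $I_j$ the function $s+r$ has 2-variation $O(1)$, so $\|h_j\|_{V^2}\lesssim c_j$. By (3.2) and (3.5), $\|f_j'\|_*\lesssim c_j$. Apply Lemma 6.1. ∎

Fix an admissible curve $\gamma$. For $|a|\le n+1$, write
$$d\partial^au=W_1+W_2,\qquad W_1=\int\ell P_1^a\,d\omega,\qquad W_2=\int\ell P_2^a\,d\omega+d\partial^aZ,$$
with the profiles evaluated at $\sigma=t-\omega\cdot x$. We have $|\partial^bZ|\lesssim\rho^2$ for $|b|\le n+2$. So there is a function $h(t)$ with $\|h\|_{L^2\cap L^\infty}\lesssim\varepsilon$ such that $|W_2|\le h$, and such that $|\partial W_2|\le h$ when $|a|\le n$.

*The quadratic part of the norm.* Apply $(I-\mathsf B)^{-1}$, which is independent of $\omega$, to this decomposition. By Lemma 3.2,
$$d\partial^au=\int\tilde\ell\,P_1^a\,d\omega+O(h+\rho^2).$$
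The energy form of $\tilde\ell$ along $\gamma$ equals $g(\tilde\ell,dt)s'\lesssim s'$. Minkowski's inequality for the seminorm $(\int\widehat A[\gamma])^{1/2}$, together with Lemma 6.2, (6.3) and (6.4), gives
$$[d\partial^au]\lesssim\varepsilon,\qquad0\le|a|\le n+1.$$

*The $*$ part of the norm.* Let $|a|\le n$. Lemma 6.2 and (6.4) give $\|(W_1\circ\gamma)'\|_*\lesssim\varepsilon$ for each component.

For $W_2$, use a unit-scale partition of unity in $t$. The derivative of the $j$-th piece of $W_2\circ\gamma$ has $L^1$ norm at most
$$C\int_{I\cap[j-1,j+1]}h\,(1+|x'-v|)\,dt.$$
These numbers are $O(\varepsilon)$ in $\ell^2$, so Lemma 6.1 gives $\|(W_2\circ\gamma)'\|_*\lesssim\varepsilon$. By (3.1), $\|(d\partial_\alpha\partial^au)[\gamma]\|_*\lesssim\varepsilon$.

Together with (6.3), this proves $\delta\lesssim\varepsilon$.

### 6.3. Proof of Theorem 1

First take data in $C_c^\infty$. The function $\delta(T)$ is continuous, as one sees by splitting curves at time $T$ and using $\|\cdot\|_*\le\|\cdot\|_{L^1}$ on the short piece. Also $\delta(0+)\lesssim\varepsilon$. We have shown that if $\delta(T)$ is below a fixed small constant, then $\delta(T)\le C\varepsilon$.

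By continuity, (4.8) and (L), the solution is global for small $\varepsilon$. Assertion (1) follows from (4.8) and (6.3). Assertion (3) follows from (4.8) and Proposition 4.1 with $N'=N+1$. Time reversal preserves the hypotheses, so the same holds for $t<0$.

General data can be approximated by $C_c^\infty$ data in the seminorm $\|(\nabla f_0,f_1)\|_{H^{N'}}$. By (L) and interpolation, the gradients of the approximating solutions converge in $C_{\rm loc}(\mathbb R;H^{N-1})$. The uniform bounds pass to the limit. By (L), the limit is the unique solution and $\partial u\in C(\mathbb R;H^N)$.

For (2), let $z^{[t]}$ be the free wave with the same Cauchy data as $z$ at time $t$. By (5.2), its profile is constant in time and equals $P[z](t)$. By (5.3) and (6.2), the map $t\mapsto\partial\tilde u^{[t]}(0)$ has 2-variation $O(\varepsilon)$ in $\dot H^{1/2}$. This bound survives the approximation, so the map has limits as $t\to\pm\infty$.

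The function $\rho$ is Lipschitz and lies in $L^4$, so it tends to 0. Hence $\|\partial Z(t)\|_{H^1}\lesssim\varepsilon\rho(t)\to0$. Thus $\partial u^{[t]}(0)$ converges in $\dot H^{1/2}$ and is bounded in $H^N$. Interpolation gives (2). ∎

## 7. Proof of Theorem 2

We construct a plane simple wave of amplitude $h$ that breaks down at a time $T\approx h^{1-k}$. We then show that it can be cut off at transverse distance of order $\sqrt T$.

Let $k\in\{2,3,4\}$ be the least index for which (N$_k$) fails. After a rotation, $\kappa=F_k(\ell\otimes\ell)\ne0$ for $\ell=(1,-1,0)$. By minimality of $k$, the function $F(b\,\ell'\otimes\ell')$ vanishes to order $k$ in $b$ for every null $\ell'$. Differentiating in $b$ and in the direction of $\ell'$ gives
$$F'(b\,\ell\otimes\ell)[\ell,\ell]=k\kappa b^{k-1}+O(|b|^k),\qquad F'(b\,\ell\otimes\ell)[\ell,dx_2]=O(|b|^{k-1}).\tag{7.1}$$
Put $g_p=m-F'(p)$.

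**The simple wave.** Let $c$ be the root near 1 of $g_p(\zeta,\zeta)=0$, where $\zeta=(c,-1,0)$. Solve $dp/db=\zeta\otimes\zeta$ with $p(0)=0$. Along this curve, $\operatorname{tr}_mp=F(p)$ and $p_{11}=b$.

Let $e(b)=\max_{|b'|\le|b|}|c(b')-1|$. Then $p=b\,\ell\otimes\ell+O(|b|e)$, and (7.1) gives $c^2-1=k\kappa b^{k-1}+O(|b|^k+|b|e)$. Therefore
$$c(b)=1+\tfrac k2\kappa b^{k-1}+O(|b|^k),\qquad p(b)=b\,\ell\otimes\ell+O(|b|^k).\tag{7.2}$$

Fix a nonzero $\beta\in C_c^\infty(-1,1)$. For small $h>0$, solve
$$\partial_tb+c(b)\partial_1b=0,\qquad b(0,x_1)=h\beta(x_1).$$
The tensor $\partial p(b)=-(\partial_1b)\,\zeta\otimes\zeta\otimes\zeta$ is symmetric. So $p(b)=\partial^2u^*$ for a solution $u^*(t,x_1)$ of the equation, which we choose to vanish for $x_1\ge t+1$.

By the method of characteristics, $u^*$ is smooth until the time
$$T=\Big(\max_y\big[-\partial_yc(h\beta(y))\big]\Big)^{-1}\approx h^{1-k}.$$
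As $t\uparrow T$, the derivative $\partial_1^3u^*=\partial_1b$ becomes unbounded along a characteristic. By (7.2), this characteristic stays in $|t-x_1|\le C_0$, with $C_0$ independent of $h$.

**A domain of dependence.** For a constant $\Lambda\ge C_0+1$, put
$$\Phi=t-x_1+\frac{\Lambda t}T+\frac{x_2^2}{8T},\qquad\Omega=\{0\le t<T,\ t-x_1\ge-1,\ \Phi<2\Lambda\}.$$
The bounded set $\Omega$ contains the above characteristic in the plane $x_2=0$. On $\Omega$ we have $x_2^2\le24\Lambda T$, so
$$m(d\Phi,d\Phi)\ge\frac{2\Lambda}T-\frac{x_2^2}{16T^2}\ge\frac\Lambda{2T}.$$
By (7.1) and (7.2),
$$|F'(\partial^2u^*)[d\Phi,d\Phi]|\le\frac{C+o(1)}T\quad\text{on }\Omega,$$
where $C$ is independent of $\Lambda$, and $o(1)\to0$ as $h\to0$ with $\Lambda$ fixed. Fix $\Lambda$ large and then take $h$ small. The level sets of $\Phi$ in $\Omega$ are then spacelike for the linearization at $u^*$.

**The data.** Let $\chi\in C_c^\infty(\mathbb R)$ equal 1 on $[-5,5]$. Multiply the Cauchy data of $u^*$ by $\chi(x_1/\Lambda)\chi(x_2/\sqrt{\Lambda T})$. The resulting data $(f_0,f_1)$ vanish for $x_1\ge1$, and agree with those of $u^*$ near $\Omega\cap\{t=0\}$. All their derivatives are $O(h)$, and their support has area $O(T^{1/2})$. Thus
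$$\|(\nabla f_0,f_1)\|_{H^N}\lesssim hT^{1/4}\approx h^{(5-k)/4}\longrightarrow0.$$

Suppose these data had a global smooth solution $u$. By finite propagation speed, $u=0=u^*$ for $x_1\ge t+1$. We claim that $u=u^*$ in $\Omega$.

If not, choose $T'<T$ such that $\operatorname{supp}(u-u^*)\cap\Omega$ is nonempty, where the support is taken in $\{0\le t\le T'\}$. Take a point of this set that minimizes $\Phi$. At that point $\partial^2u=\partial^2u^*$. Near it, $u-u^*$ therefore solves a linear hyperbolic equation for which $t$ and $\Phi$ are both time functions. The difference has zero Cauchy data and vanishes where $\Phi$ is smaller. By local uniqueness it vanishes near the point, a contradiction.

Hence $\partial_1^3u$ is unbounded on the bounded set $\Omega$, which contradicts the smoothness of $u$. ∎
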